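\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\z}{\mathfrak z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{Anomalous behavior of interacting oscillators beyond the high-temperature regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equilibrium fluctuations of the Bernardin--Stoltz chain with a general potential and a weak Hamiltonian part, without assuming that the temperature is high. The sound mode converges to the stochastic Burgers equation, with an explicit viscosity which exceeds that of the noise unless the potential is harmonic or of Toda type. We identify the limiting correlations of the heat mode up to and including the threshold at which $3/2$-L\'evy behavior breaks down. At the threshold the limit is expressed through the Burgers equation, and its symbol is of order $|p|^{5/3}$ at most small wave numbers $p$. For even potentials, $3/2$-L\'evy behavior persists under a logarithmic smallness condition.
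\end{abstract}

\section{Introduction}

One-dimensional systems with several conservation laws usually transport energy faster than diffusively. Nonlinear fluctuating hydrodynamics (NLFH) \cite{vB,Sp} explains this by expanding the currents to second order in the normal modes. For the chain of Bernardin and Stoltz \cite{BS}, a Hamiltonian dynamics of strength $\alpha$ perturbed by nearest-neighbor exchanges, there are two modes \cite{SS}. Generically, the sound mode should belong to the KPZ class and the heat mode should spread like a $5/3$-L\'evy process. For an even potential at zero tension, one expects diffusion for the former and a $3/2$-L\'evy process for the latter.

Rigorous results have required the potential to be special, or nearly so. The $3/2$-L\'evy limit was obtained for the harmonic potential in \cite{BGJ1,BGJ2}, and the stochastic Burgers (SB) equation for the Toda potential in \cite{ABGS}. In \cite{BGJS} the $3/2$-L\'evy limit was extended to $\eta^2/2+n^{-b}\eta^4/4$ with $b>1/4$, where $n$ is the scaling parameter, and was conjectured for $0\le b\le1/4$. The closest work to ours is that of Gon\c calves and Hayashi \cite{GH}, who treat $V_\beta(\eta)=\beta^{-2}V(\beta\eta)$ for general $V$ as $\beta\to0$. They derive the SB equation when $n\beta^4\to0$ and $V^{(4)}(0)=V^{(3)}(0)^2$, and the $3/2$-L\'evy limit when $\beta$ decays polynomially fast enough. Hayashi and Olla \cite{HO} obtain the SB equation for a weakly anharmonic chain with three conservation laws.

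The obstruction is that the noise conserves $\sum_jf(\eta_j)$ for every $f$. For a general potential, the volume current has a one-site component which the noise cannot average, and the hypotheses above make it vanish or be negligible. In this paper we average it with the help of the Hamiltonian part. This gives three results.
\begin{enumerate}
\item The sound mode converges to the SB equation for a fixed general potential at a fixed temperature, with an explicit extra viscosity. At high temperature, both hypotheses of \cite{GH} quoted above can be dropped.
\item For the heat mode, we find the sharp range of the $3/2$-L\'evy limit when $V^{(3)}(0)\neq0$, and a new limit on the boundary of that range. This limit occurs at fixed temperature for $\alpha=n^{-1/3}$, and it exhibits the exponent $5/3$.
\item For even potentials the $3/2$-L\'evy limit holds at fixed temperature whenever $\alpha^2\log n\to0$. With $\alpha=1$, the same theorem proves the conjecture of \cite{BGJS} for every $b>0$.
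\end{enumerate}
We do not reach the full NLFH prediction, which concerns a fixed potential with $\alpha=1$. We also obtain the exponent $5/3$ only in an averaged sense, and not as convergence to a $5/3$-stable process.

Several ideas come from earlier work. The fluctuation--dissipation relation follows the non-gradient method of \cite{Va,LY}, here with an explicit corrector. Resolvent estimates graded by degree go back to \cite{LQSY}, and were applied to this chain in \cite{BG,BGJS}. The energy estimate is the second-order Boltzmann--Gibbs principle of \cite{GJ,GJS}. Modes with different velocities were decoupled in \cite{CGMO,HO}. The hierarchy in Section \ref{sec:heat} is the Fock-space form of the Burgers generator of \cite{GP2}, which we need to solve on the imaginary axis. That the heat mode is driven by the KPZ current correlation was predicted in \cite{vB}.

\subsection*{Organization of the Paper}
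Section \ref{sec:results} contains the model and the results. Sections \ref{sec:res} and \ref{sec:fd} give the estimates common to both theorems, which are proved in Sections \ref{sec:sb} and \ref{sec:heat}. The appendix contains heuristics.

\subsection*{Notation}
We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $n$, and $a\asymp b$ if also $b\lesssim a$. The index $n$ is usually omitted. For a function $f$ of one variable, $f_x=f(\eta_x)$. The shift $\tau_x$ sends $f_0$ to $f_x$, and $\hat\varphi(p)=\int e^{ipy}\varphi(y)dy$.

\section{Statement of Results}\label{sec:results}

\subsection{Model Description}
Let $W=W_n$ be a potential, $\xi=W'$, and $\alpha=\alpha_n>0$ a bounded sequence. On $\R^\Z$ consider
\[
L=S+\alpha A,\qquad S=\frac12\sum_j\nabla_{j,j+1},\qquad A=\sum_j(\xi_{j-1}-\xi_{j+1})\partial_{\eta_j},
\]
where $\nabla_{j,j+1}\Phi=\Phi(\eta^{j,j+1})-\Phi(\eta)$ and $\eta^{j,j+1}$ is $\eta$ with $\eta_j,\eta_{j+1}$ exchanged. Let $\mu\propto e^{-W}d\eta$ and $\nu=\mu^{\otimes\Z}$. Temperature and tension are absorbed into $W$ and $\alpha$. We write $E$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the mean, scalar product and norm under $\mu$ or $\nu$, and $\bar f=f-Ef$.

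A sequence of continuous functions is \emph{tame} if its $L^q(\mu_n)$-norms have a finite upper limit for every $q<\infty$. It is $C^j$-tame if its derivatives of order at most $j$ are tame.

\begin{assumption}\label{ass}
The $W_n$ are $C^3$ and converge in $C^2$ on compact sets to some $W_\infty$. The sequence $\xi$ is $C^2$-tame, and for some $K_0$ we have $\sgn(\eta)W_n'(\eta)\ge1/K_0$ when $|\eta|\ge K_0$.
\end{assumption}

Put $\chi=E\xi'=\|\xi\|^2$. We measure anharmonicity by any bounded sequence $\delta=\delta_n>0$ such that $(\xi'-\chi)/\delta$ is tame. A fixed confining polynomial, convex or not, is allowed with $\delta=1$. The setting of \cite{GH} is $W=V_\beta-\lambda\eta$ with $\beta\to0$. There Assumption \ref{ass} follows from \cite[Assumption 2.1, Lemma 2.2]{GH}, and $\delta=\beta^{k_*-2}$, where $k_*\ge3$ is the least order with $V^{(k_*)}(0)\ne0$.

As in \cite{GH}, we assume that the infinite dynamics is well defined. Precisely, there is a translation-invariant, $\nu$-stationary Markov process solving the martingale problem for $L$ on local $C^1$ functions with enough moments, and its time reversal solves that for $S-\alpha A$. See \cite{BS,BG} for constructions. Its expectation is denoted by $\E$.

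\subsection{Invariant Measure and Static Estimates}
Let $\partial^*=-\partial+\xi$ be the adjoint of $\partial$ in $L^2(\mu)$. In particular $\langle\xi,f\rangle=Ef'$.

\begin{lemma}\label{lem:static}
If $h$ is tame, so is its centered primitive. If moreover $Eh=0$, then $\mathcal Gh(\eta)=e^{W(\eta)}\int_\eta^\infty he^{-W}$ is $C^1$-tame, and
\[
\partial^*\mathcal Gh=h,\qquad E\mathcal Gh=\langle h,\eta\rangle,\qquad\langle\mathcal Gh,\xi\rangle=\langle h,W\rangle .
\]
\end{lemma}
\begin{proof}
For $y\ge\eta\ge K_0$ we have $W(y)-W(\eta)\ge(y-\eta)/K_0$. Hence $\eta$ is tame, and H\"older's inequality gives
\[
|\mathcal Gh(\eta)|^q\lesssim\int_\eta^\infty|h(y)|^qe^{W(\eta)-W(y)}dy,\qquad\Big|\int_{K_0}^\eta h\Big|^q\le\eta^{q-1}\int_{K_0}^\eta|h|^q .
\]
By Fubini, the $\mu$-integrals over $[K_0,\infty)$ are $\lesssim E[(1+|\eta|)^q|h|^q]$. The negative half-line is symmetric, and on $[-K_0,K_0]$ the density of $\mu$ is comparable to $1$. Finally $(\mathcal Gh)'=\xi\mathcal Gh-h$, and the identities follow by integration by parts.
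\end{proof}

The \emph{heat mode} and the \emph{sound mode} are the orthonormal functions
\[
e=\bar W/\varsigma,\qquad s=(\bar\eta-\rho\bar W)/\sigma,\qquad\text{where }\rho=\langle\eta,\bar W\rangle/\varsigma^2
\]
and $\varsigma,\sigma>0$ are normalizations. A centered one-site function orthogonal to $s$ and $e$ is called \emph{non-conserved}. Since $\langle\xi,e\rangle=0$ and $\langle\xi,s\rangle=1/\sigma$, the function $r=\xi-s/\sigma$ is non-conserved. Put $g=\mathcal Gr$ and
\begin{equation}\label{eq:coef}
c=\frac2{\sigma^2},\qquad G=\frac{\langle r,s^2\rangle}\sigma-\frac\rho{\sigma^3},\qquad D=\frac12+\frac{c\|g\|^2}\chi .
\end{equation}
In limiting objects, $c,D,\sigma,\varsigma$ are evaluated at $W_\infty$.

By Lemma \ref{lem:static}, $(\xi-\chi\bar\eta)/\delta$ is tame. Hence $\rho,G=O(\delta)$, the function $r/\delta$ is $C^1$-tame, and $g/\delta$ is $C^2$-tame. The currents are given by $As_0=\tau_{-1}J-J$ and $Ae_0=\tau_{-1}J^e-J^e$, with
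\[
J=\frac c2(s_0+s_1)+\tilde J,\qquad\tilde J=\frac{r_0+r_1-\rho\,\xi_0\xi_1}\sigma,\qquad J^e=\frac{\xi_0\xi_1}\varsigma .
\]

\subsection{Main Results}
Consider the SB equation
\begin{equation}\label{eq:sbe}
\partial_t\mathcal Y=D\partial_x^2\mathcal Y-\Lambda\partial_x\mathcal Y^2+\sqrt{2D}\,\partial_x\dot{\mathcal W}.
\end{equation}
A \emph{stationary energy solution} \cite{GJ,GP1} is a continuous $\mathcal S'(\R)$-valued process with standard white-noise marginals and the following two properties. First, the functionals $\mathcal A^\varepsilon_{t',t}(\varphi)=\int_{t'}^t\int\mathcal Y_{t''}(\varepsilon^{-1}1_{[x,x+\varepsilon)})^2\varphi'(x)\,dx\,dt''$ satisfy
\[
\E|\mathcal A^\varepsilon_{t',t}-\mathcal A^{\varepsilon'}_{t',t}|^2\lesssim\varepsilon(t-t')\|\varphi'\|_{L^2}^2\qquad(\varepsilon'<\varepsilon).
\]
Second, with $\mathcal A_t=\lim_{\varepsilon\to0}\mathcal A^\varepsilon_{0,t}$, the process $\mathcal Y_t(\varphi)-\mathcal Y_0(\varphi)-D\int_0^t\mathcal Y(\varphi'')-\Lambda\mathcal A_t(\varphi)$ is a martingale with bracket $2Dt\|\varphi'\|^2_{L^2}$, and the same holds for the time reversal with $-\Lambda$. Such a solution is unique in law and coincides with the Cole--Hopf solution \cite[Theorem 2.4]{GP1}.

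\begin{theorem}[The sound mode]\label{thm:sound}
Let $\ell=\ell_n$ be such that $\alpha\ell\to\infty$, $\alpha\delta\ell^{1/2}=O(1)$ and $\alpha G\ell^{1/2}\to\Lambda$. Then
\[
\mathcal Y^n_t(\varphi)=\ell^{-1/2}\sum_x\varphi(x/\ell-\alpha c\ell t)\,s(\eta_x(\ell^2t))
\]
converges in law in $D([0,T],\mathcal S'(\R))$ to the stationary energy solution of \eqref{eq:sbe}.
\end{theorem}

\begin{remark}\label{rem:sound}
For a fixed potential, $\ell=n$ and $\alpha=n^{-1/2}$, we get $\Lambda=G$. We have $D=1/2$ only if $W'$ is an affine combination of $\eta$ and $W$, that is, for the harmonic and Toda potentials.

For $W=V_\beta-\lambda\eta$ and $c_3=V^{(3)}(0)$, Taylor's formula gives $\xi=\eta-\lambda+c_3\beta V_\beta+O(\beta^2)$. Hence $r=O(\beta^2)$, and both $-\rho$ and $G$ equal $c_3\beta+O(\beta^2)$. So $\sqrt n\alpha\beta\to1$ alone yields the equation of \cite[Theorem 2.13]{GH}, provided the exact mode $s$ and velocity $c$ are used.
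\end{remark}

The two-point function of \eqref{eq:sbe} is a symmetric probability measure $\mathsf S(t,dx)$ \cite[Section 1.3]{BQS}. Let $\mathsf m(t)$ be its second moment. For $w>0$, define
\begin{equation}\label{eq:Sigma}
\Sigma(w)=\frac1{\Lambda^2}\Big(\frac{w^2}2\int_0^\infty e^{-wt}\mathsf m(t)dt-D\Big)\ \text{ if }\Lambda\ne0,\qquad\Sigma(w)=\frac1{\sqrt{2Dw}}\ \text{ if }\Lambda=0.
\end{equation}
This is the Laplace transform of the total correlation of the current $\mathcal Y^2$. Set
\[
\theta=\min\{n^2,(n/\alpha)^{3/2}\},\qquad\mathcal X^n_t(\varphi)=n^{-1/2}\sum_x\varphi(x/n)\,e(\eta_x(\theta t)).
\]

\begin{theorem}[The heat mode]\label{thm:heat}
Suppose that $n\alpha^3\to\gamma^3\in[0,\infty]$, and that one of the following holds:
\begin{enumerate}
\item[(a)] $n\alpha^3\delta^4=O(1)$ and $(n\alpha^3)^{1/4}G\to\Lambda$;
\item[(b)] the $W_n$ are even and $\alpha^2\delta^2\log n\to0$, in which case we set $\Lambda=0$.
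\end{enumerate}
Then $\Sigma$ extends analytically to $\Re w>0$ and continuously to $\{\Re w\ge0,\,w\neq0\}$, with $\Re\Sigma\ge0$. For $t\ge0$ and $\varphi,\psi\in\mathcal S(\R)$,
\[
\lim_{n\to\infty}\E[\mathcal X^n_t(\varphi)\mathcal X^n_0(\psi)]=\frac1{2\pi}\int e^{-t\Gamma(p)}\hat\varphi(p)\overline{\hat\psi(p)}\,dp,\qquad\Gamma(p)=\frac{\mathfrak b}2p^2+\frac{\mathfrak a\,c^2}{4\varsigma^2}\,p^2\,\Sigma(icp),
\]
where $\mathfrak a=\min\{1,\gamma^{3/2}\}$ and $\mathfrak b=\min\{1,\gamma^{-3/2}\}$.
\end{theorem}

When $\Lambda=0$, the second term of $\Gamma$ is a multiple of $|p|^{3/2}(1-i\sgn p)$, the symbol of a totally skewed $3/2$-stable process. When $\Lambda\ne0$ it behaves differently.

\begin{corollary}[The exponent $5/3$]\label{cor}
Let $\Lambda\neq0$. As $p_0\downarrow0$,
\[
\frac1{p_0}\int_0^{p_0}\Re\Gamma(p)\,dp\asymp p_0^{5/3}.
\]
Moreover, for each $\varepsilon>0$ there is $M$ such that, for all small $p_0$, we have $M^{-1}\le|\Gamma(p)|/p^{5/3}\le M$ on $(p_0,2p_0)$ outside a set of measure $\varepsilon p_0$.
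\end{corollary}

\begin{remark}
Take $\alpha=n^{-\kappa}$ and $\beta=n^{-b}$ in the setting of \cite{GH}. Case (a) gives $\Lambda=0$ whenever
\[
4b(k_*-2)>1-3\kappa,
\]
whereas \cite[Theorem 2.16]{GH} requires $b\ge1/4$ for $k_*=3$ and $b\ge1/(2k_*-4)$ otherwise. For $k_*=3$ our range is sharp, since $\Lambda\ne0$ on its boundary. In particular, the corner $k_*=3$, $\kappa=0$, $\beta=n^{-1/4}$ has to be excluded from the statement in \cite{GH}.

For the harmonic potential and $\gamma=\infty$ we find $\Gamma(p)=|p|^{3/2}(1-i\sgn p)$. The additional factor $2^{-1/2}$ in \cite{BGJ1,GH} corresponds to exchanges at rate $1$ instead of $1/2$.
\end{remark}

\section{Resolvent Estimates}\label{sec:res}

\subsection{Fourier Decomposition}
A \emph{monomial} is a product of centered functions, its \emph{legs}, placed at distinct sites. Its \emph{degree} is the number of legs. Monomials with different supports are orthogonal, and $S$ preserves the degree. Legs are always tame, and $C^1$-tame when $A$ acts on them. Constants may depend on the degree. We have
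\[
A=\sum_jX_j,\qquad X_j=\xi_j\partial_{j+1}-\xi_{j+1}\partial_j=\partial_j^*\partial_{j+1}-\partial_{j+1}^*\partial_j .
\]
The operator $X_j$ anticommutes with the exchange of $j$ and $j+1$, and $X_j\Phi$ has mean zero in $(\eta_j,\eta_{j+1})$.

For $|k|\le\pi$ put $\Phi^\flat=\sum_xe^{-ikx}\tau_x\Phi$, a formal sum. Let $\mathcal H_k$ be the completion of the local functions for $\langle\Phi,\Psi\rangle_k=\operatorname{Cov}(\Phi^\flat,\Psi)$. In $\mathcal H_k$ constants vanish and $\tau_1=e^{ik}$. The semigroup commutes with translations, so it is a direct integral of contraction semigroups $P^k_t$ on $\mathcal H_k$. For almost every $k$, the generator $L_k$ extends $L$ and $L_k^*$ extends $S-\alpha A$. We consider only such $k$.

Let $\z=\Re z>0$ and
\[
\|\Phi\|_1^2=\langle(\z-S)\Phi,\Phi\rangle_k=\z\|\Phi\|_k^2+\tfrac14E|\nabla_{0,1}\Phi^\flat|^2 .
\]
A functional $u=\langle\cdot,\mathsf h\rangle_k$ is \emph{admissible} if
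\begin{equation}\label{eq:adm}
\|\mathsf h\|_1\lesssim1\qquad\text{and}\qquad|u((z-L)\Phi)|\lesssim\|\Phi\|_1\ \text{ for local }\Phi.
\end{equation}
In that case $|u((\alpha A-i\Im z)\Phi)|\lesssim\|\Phi\|_1$ as well.

\begin{lemma}\label{lem:adm}
Let $\mathsf R=(z-L_k)^{-1}$. If $\|a\|_k=1$, then $\z^{1/2}\langle\mathsf R\,\cdot,a\rangle_k$ is admissible. For each $\Psi$ there is an admissible $u$, with universal constants in \eqref{eq:adm}, such that $\Re\langle\mathsf R\Psi,\Psi\rangle_k=|u(\Psi)|^2$.
\end{lemma}
\begin{proof}
For $\mathsf h$ in the domain of $L_k$, dissipativity applied to $\mathsf h-\Phi$ gives
\[
\Re\langle(z-L_k)\mathsf h,\mathsf h\rangle_k\ge2\Re\langle\mathsf h,(\z-S)\Phi\rangle_k-\|\Phi\|_1^2 .
\]
The supremum over local $\Phi$ is $\|\mathsf h\|_1^2$. The same holds for the adjoint, and the first claim follows.

For the second, let $N^2=\Re\langle\mathsf R\Psi,\Psi\rangle_k$ and $u=\langle\cdot,\mathsf R\Psi+\mathsf R^*\Psi\rangle_k/2N$. Both vectors have $\|\cdot\|_1\le N$. Also $u(\Psi)=N$ and $u((z-L)\Phi)=\langle(\z-S)\Phi,\mathsf R\Psi\rangle_k/N$.
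\end{proof}

For legs $\mathbf f=(f^0,\dots,f^d)$ and distinct sites, put $u_{\mathbf f}(x)=u(f^0_{x_0}\cdots f^d_{x_d})$. Extend $u_{\mathbf f}$ to $\Z^{d+1}$ by moving each $x$, in a translation-covariant way, to a tuple of distinct sites at bounded distance. Then $u_{\mathbf f}(x+\mathbf 1)=e^{ik}u_{\mathbf f}(x)$, and its $\ell^2$-norms are taken modulo translations.

\begin{lemma}\label{lem:ker}
Assume the first bound in \eqref{eq:adm}.
\begin{enumerate}
\item[(i)] $|u(\nabla_{j,j+1}\Psi)|\lesssim\|\Psi\|$. Hence $|u(\Psi)|\lesssim\|\Psi\|$ if $\Psi$ is odd under the exchange of two sites at bounded distance.
\item[(ii)] $\z\|u_{\mathbf f}\|_2^2+\|\nabla u_{\mathbf f}\|_2^2\lesssim1$, where $\nabla$ is the gradient on $\Z^{d+1}$.
\item[(iii)] The $\ell^2$-norm of $u_{\mathbf f}$ is $O(\z^{-1/4})$ on each hyperplane $\{x_i-x_l=j\}$, and $O(\log^{1/2}(2+1/\z))$ on the intersection of two non-parallel ones.
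\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from $\langle\nabla_{0,1}\Psi,\mathsf h\rangle_k=\langle\Psi,\nabla_{0,1}\mathsf h^\flat\rangle$. By duality, (i) bounds in $\ell^2$ the increments of $u_{\mathbf f}$ under exchanges. Two tuples of distinct sites at bounded distance are joined by boundedly many exchanges. Together with Bessel's inequality, this gives (ii). For (iii), take the constrained differences as coordinates and apply the Schwarz inequality in the dual variables. The constant squared is $\int_{[-\pi,\pi]^m}(\z+|q|^2)^{-1}dq$ with $m=1$ or $2$.
\end{proof}

In the rest of this section $u$ is admissible, $p\ne0$ is fixed, and we are in one of two regimes:
\begin{enumerate}
\item[(S)] $\alpha\ell\to\infty$, $k\ell\to p$, and $z=w\ell^{-2}-i\alpha ck$ with $w>0$;
\item[(H)] $n\alpha\to\infty$, $\ell=(n/\alpha)^{1/2}$, $k=p/n$, and $z=w_0/\theta$ with $w_0>0$.
\end{enumerate}
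In (H) we set $w=icp$; there $\alpha k=p\ell^{-2}$ and $\z\ell^2\to0$. Let $\bar p=\lim k\ell$, which is $p$ in (S) and $0$ in (H). In both regimes
\[
\alpha\ell\to\infty,\qquad\ell^{-3}+k^2\lesssim\z\lesssim\ell^{-2},\qquad|z|\lesssim\alpha/\ell,\qquad\ell^2(z+i\alpha c\sin k)\to w .
\]
Let $v=u$ in (S), and $v=u-u(e_0)\langle\cdot,e_0\rangle_k$ in (H). Lemma \ref{lem:ker} applies to $v$, and $v=u$ on the orthogonal complement of $e_0$.

\subsection{Non-conserved Functions}
For a kernel $K$ on $\Z^d$, let $\|K\|_*=\min_{i\ne l}\sum_j\|K1_{y_i-y_l=j}\|_2$, with the convention $y_0=0$. The next lemma is where the Hamiltonian part supplies the missing dissipation.

\begin{lemma}\label{lem:nc}
Let $h$ be tame and non-conserved. Let $P=\sum_yK(y)f^1_{y_1}\cdots f^d_{y_d}$, where the legs are $C^1$-tame and $K$ is supported on distinct $y_i$ with $|y_i|\ge3$. Then
\[
|u(h_0P)|\lesssim\alpha^{-1}\|K\|_2+\min\big\{\ell^{3/4}\|K\|_2,\ \sqrt{\log\ell}\,\|K\|_*\big\}.
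\]
For $d=0$ this reads $|u(h_0)|\lesssim\alpha^{-1}+\ell^{3/4}$.
\end{lemma}
\begin{proof}
Let $\tilde g=\mathcal Gh$, so that $E\tilde g=E\tilde g'=0$, and put $\mathsf C^h=\tilde g_0(\xi_1-\xi_{-1})$. Only a bond carrying both legs can lower the degree. We have $X_0(\tilde g_0\xi_1)=h_0\xi_1'-\tilde g_0'(\partial^*\xi)_1$, and similarly for $X_{-1}$. Hence
\begin{equation}\label{eq:AC}
A\mathsf C^h=2\chi h_0+(\text{terms of degree two or three}).
\end{equation}
Write $A(\mathsf C^hP)=(A\mathsf C^h)P+\mathsf C^hAP$. The functions $\mathsf C^hP$ and $\mathsf C^hAP$ are odd under the exchange of the sites $\pm1$. Their norms are $O(\|K\|_2)$, because $X_j$ always leaves a leg on its bond. By \eqref{eq:adm} and Lemma \ref{lem:ker}(i), $\alpha|u((A\mathsf C^h)P)|\lesssim\|K\|_2$.

The higher terms of \eqref{eq:AC}, multiplied by $P$, only involve kernels of $u$ restricted to hyperplanes. Apply Lemma \ref{lem:ker}(iii), either directly or after slicing $K$ along $y_i-y_l=j$.
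\end{proof}

Let $\diamond$ be the multilinear product which equals the usual product on monomials with disjoint supports, and zero on other pairs of monomials. Let $F=F_n$ be bounded in $C_c^\infty(\R^{d+1})$, and let $\psi^i$ be centered local functions. We define the \emph{bracket}
\[
[F;\psi^0,\dots,\psi^d]=\ell^{-1-d/2}\sum_{x\in\Z^{d+1}}F(x/\ell)\,\tau_{x_0}\psi^0\diamond\dots\diamond\tau_{x_d}\psi^d .
\]
In $\mathcal H_k$, brackets are the same as sums $\ell^{-d/2}\sum_yF(y/\ell)\,\psi^0\diamond\tau_{y_1}\psi^1\diamond\cdots$ anchored at the origin: average the translates of such a sum against $e^{-ikx}$ times a bump function. A summation by parts replaces an entry $\psi-\tau_1\psi$ by $\psi$, and $F$ by $\ell^{-1}$ times a difference quotient. Brackets with one-site entries have $\|\cdot\|_1\lesssim1/\ell$.

Call a local function \emph{fast} if its component of degree one is a sum of non-conserved functions. Thus $\tilde J$ and $J^e$ are fast.

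\begin{lemma}\label{lem:br}
The value of $v$ on a bracket is $O(\ell^{5/4})$. It is $O(\ell^{3/4})$ if an entry has degree at least two, and $O(\sqrt{\log\ell})$ if an entry has degree at least three. It is $o(\ell)$ if the legs are $C^1$-tame and an entry is fast. In degree one, $v=O(\ell)$ in \textup{(S)} and $v=o(\ell)$ in \textup{(H)}.
\end{lemma}
\begin{proof}
In total degree at least two, the first three bounds follow from Lemma \ref{lem:ker}(iii), since a box meets $O(\ell)$ parallel hyperplanes. For a non-conserved entry use Lemma \ref{lem:nc} and $\alpha^{-1}=o(\ell)$. The terms with another leg within distance two of that entry contribute $O(\ell^{-1/2}\ell^{3/4})$.

In degree one, (S) follows from $\z\asymp\ell^{-2}$. In (H) only $u(s_0)$ remains. Taking $\Phi=s_0$ in \eqref{eq:adm} gives $\alpha c\sin k\;u(s_0)=O(\z^{1/2})+O(\alpha k)u(\tilde J)$, so $u(s_0)=O(\ell^2\z^{1/2})+o(\ell)=o(\ell)$.
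\end{proof}

\subsection{Local Limits}
Let $U^n_{\mathbf f}(y)=\ell^{d/2-1}v_{\mathbf f}(\ell y)$, interpolated multilinearly. By Lemma \ref{lem:ker}, $\nabla U^n_{\mathbf f}$ is bounded in $L^2$ modulo translations, and $U^n_{\mathbf f}$ is $O((\z\ell^2)^{-1/4})$ in $L^2_{\rm loc}$. Let $\mathsf k^n_{\mathbf f}$ be $0$ in (S), and the mean of $U^n_{\mathbf f}$ over the unit cube in (H). Then
\begin{equation}\label{eq:const}
\mathsf k^n_{\mathbf f}=O(\ell^{1/4}),\qquad k\ell\,\mathsf k^n_{\mathbf f}\to0 .
\end{equation}
Along a subsequence, $U^n_{\mathbf f}-\mathsf k^n_{\mathbf f}\to U_{\mathbf f}$ weakly in $H^1_{\rm loc}$. The convergence is therefore strong in $L^2_{\rm loc}$, also on hyperplanes. The limit satisfies $U_{\mathbf f}(y+t\mathbf 1)=e^{i\bar pt}U_{\mathbf f}(y)$, and $\nabla U_{\mathbf f}\in L^2$ modulo translations. In (S), also $U_{\mathbf f}\in L^2$.

By Lemma \ref{lem:ker}(iii) the omitted diagonals are negligible. So, for fixed $x\ne x'$,
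\begin{equation}\label{eq:riem}
\begin{aligned}
\ell^{-1}v([F;\mathbf f])&=\int FU^n_{\mathbf f}+o(1),\\
\ell^{-1/2}v([F;a_xb_{x'},f^1,\dots,f^d])&=\int F(y)\,U^n_{a,b,f^1,\dots,f^d}(y_0,y_0,y_1,\dots,y_d)\,dy+o(1).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:lim}
If a leg is non-conserved, then $U_{\mathbf f}=0$ and $\mathsf k^n_{\mathbf f}\to0$. Suppose all legs are $s$ or $e$, and one is $e$. Then $U_{\mathbf f}=0$ in \textup{(S)}, and also in \textup{(H)} if one leg is $s$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{lem:br} and \eqref{eq:riem}. For the second, take $\Phi=[F;\mathbf f]$ with $F$ vanishing near all diagonals. Then $A$ acts on each leg separately and produces the current $J$ or $J^e$. The fast parts are negligible, so \eqref{eq:adm}, divided by $\alpha$, gives
\[
\int\Big(\sum_{i:f^i=s}\partial_iF+i\bar pF\Big)U_{\mathbf f}=0 .
\]
Since $\sum_i\partial_iU_{\mathbf f}=i\bar pU_{\mathbf f}$, we get $\sum_{i:f^i=e}\partial_iU_{\mathbf f}=0$ almost everywhere. If both kinds of legs occur, this direction is non-trivial modulo translations. Square integrability then forces $\nabla U_{\mathbf f}=0$, whence $U_{\mathbf f}=0$. If all legs are $e$, we get $\bar pU_{\mathbf f}=0$.
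\end{proof}

\section{The Fluctuation--Dissipation Relation}\label{sec:fd}
Let $\mathsf f$ be the centered primitive of $g$, and $\mathsf f^\perp$ its non-conserved part. Since $\langle\mathsf f,\xi\rangle=0$ and $\langle\mathsf f,r\rangle=\|g\|^2$,
\begin{equation}\label{eq:f}
\mathsf f^\perp=\mathsf f+\sigma\|g\|^2s-\langle\mathsf f,e\rangle e,\qquad A\mathsf f_0=(\xi_{-1}-\xi_1)g_0 .
\end{equation}
For $R\in\mathbb N$, define
\[
\mathsf C=\sum_{y\ne0}\sgn(y)\Big(1-\frac{|y|-1}R\Big)_+g_0\xi_y,\qquad\mathfrak F=\frac{\alpha^{-1}\mathsf f^\perp_0-\mathsf C}{\sigma\chi}.
\]
As in \eqref{eq:AC}, $A\mathsf C=2\chi r_0+q_2+q_3$, with $q_i$ of degree $i$. Put
\[
q=-\frac\rho\sigma\xi_0\xi_1-\frac{q_2}{\sigma\chi}.
\]
Then $q$ is a finite sum of monomials $a_xb_{x'}$ with $a/\delta$ and $b$ both $C^1$-tame. We claim that, summing over these monomials,
\begin{equation}\label{eq:mass}
\sum\langle a,s\rangle\langle b,s\rangle=G .
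\end{equation}
Indeed, let $N$ be the sum of $s_x$ over a large interval. Then $AN$ lives at the endpoints and $\mathsf C$ has degree two, so $\langle A\mathsf C,N^2\rangle=-2\langle\mathsf C,N\,AN\rangle=0$. This gives $\langle q_2,N^2\rangle=-2\chi\langle r,s^2\rangle$. The left side of \eqref{eq:mass} is $\frac12\langle q,N^2\rangle$, which therefore equals $G$.

Abbreviate $[\psi]=[F;\psi,s,\dots,s]$. We write $\mathrm{err}$ for any quantity with $\limsup_n|\mathrm{err}|\le CR^{-1/2}$, where $C$ does not depend on $R$.

\begin{proposition}\label{prop:fd}
In \textup{(S)} or \textup{(H)}, assume either $\alpha\delta\ell^{1/2}=O(1)$, or that $\alpha\delta\sqrt{\log\ell}\to0$ and $F$ vanishes near all diagonals. Then
\[
v([\alpha\tilde J])-v((z-L)[\mathfrak F])=(D-\tfrac12)\,v([s_0-s_1])+\alpha v([q])+\mathrm{err}.
\]
\end{proposition}
\begin{proof}
The operator $A$ obeys the Leibniz rule on brackets, except for terms in which two entries have a leg on the same bond. These terms vanish if $F$ vanishes near the diagonals.

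\emph{Step 1: the one-site corrector.} We have $\alpha^{-1}v((z-S)[\mathsf f^\perp])\to0$, because $\|[\mathsf f^\perp]\|_1\lesssim1/\ell$, $|\Im z|\lesssim\alpha/\ell$, and $\mathsf f^\perp$ is fast. When $A$ acts on an entry $s$, a summation by parts gives $\ell^{-1}$ times a bracket with a fast entry. This is $o(1)$.

Consider the exceptional terms at the bond $j$. Freeze at $j/\ell$ the two arguments of $F$ which lie on this bond. The resulting function is odd at the bond, because $X_j$ anticommutes with the exchange, and it has norm $O(\ell^{-3/2})$. By Lemma \ref{lem:ker}(i), the $O(\ell)$ bonds contribute $O(\ell^{-1/2})$. The freezing error is $\ell^{-3/2}$ times a sum of brackets, hence $O(\ell^{-1/4})$.

Now use \eqref{eq:f} and discard the gradients of $\tilde J$ and $J^e$, which are fast. We obtain
\[
\alpha^{-1}v((L-z)[\mathsf f^\perp])=v([A\mathsf f_0])+c\sigma\|g\|^2v([s_0-s_1])+o(1).
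\]

\emph{Step 2: the noise acting on $\mathsf C$.} Write $S[\mathsf C]=\frac12\sum_j\nabla_{j,j+1}[\mathsf C]$. The terms in which the legs $g$ and $\xi$ are swapped with each other carry the factor
\[
\tfrac12\big(F(\tfrac j\ell,\cdot)+F(\tfrac{j+1}\ell,\cdot)\big)\,(\xi_jg_{j+1}-\xi_{j+1}g_j).
\]
They add up to $[A\mathsf f_0]$, up to $\ell^{-1}$ times brackets with an entry of degree two. Any other exchange alters the coefficient of $\mathsf C$ by at most $1/R$, on $O(R)$ values of $y$, and alters $F$ by $O(1/\ell)$. The remaining terms at the bond $j$ are thus odd and have norm $\lesssim\ell^{-1}(R^{-1/2}+o(1))$. By Lemma \ref{lem:ker}(i),
\[
v(S[\mathsf C])=v([A\mathsf f_0])+\mathrm{err}.
\]

\emph{Step 3: the Hamiltonian part acting on $\mathsf C$.} Both $zv([\mathsf C])$ and the terms where $A$ acts on an entry $s$ are $O(\ell^{-1}\ell^{3/4})$. The exceptional terms are $\delta\ell^{-1/2}$ times brackets with an entry of degree at least two. They contribute $O(\alpha\delta\ell^{1/4})=o(1)$ under the first hypothesis, and they vanish under the second. Finally $\alpha v([q_3])=O(\alpha\delta\sqrt{\log\ell})$. Hence
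\[
v((\alpha A-z)[\mathsf C])=2\alpha\chi\,v([r_0])+\alpha v([q_2])+o(1).
\]
Combine the three steps, using $v([r_1-r_0])=o(1)$ and $c\|g\|^2/\chi=D-\frac12$.
\end{proof}

\section{Proof of Theorem \ref{thm:sound}: The SB Equation}\label{sec:sb}

\subsection{The Martingale Decomposition}
For a centered local function $\psi$, put
\[
Z_t(\psi)=\ell^{1/2}\sum_x\varphi'(x/\ell-\alpha c\ell t)\,\tau_x\psi(\eta(\ell^2t)).
\]
Dynkin's formula and Taylor's formula give
\begin{equation}\label{eq:dyn}
\mathcal Y^n_t(\varphi)=\mathcal Y^n_0(\varphi)+\int_0^t\Big(\tfrac12\mathcal Y^n(\varphi'')+Z(\alpha\tilde J)+\mathcal E^n\Big)+M_t,
\end{equation}
where $M$ is a martingale and $\mathcal E^n\to0$ in $L^2$, uniformly in time.

Suppose $\hat\varphi$ has compact support. The component of $Z_t(\psi)$ at $k=p/\ell$ is $\ell^{3/2}\widehat{\varphi'}(p)e^{i\alpha ck\ell^2t}\psi$. The Fej\'er kernel is bounded by a multiple of the Poisson kernel, so Lemma \ref{lem:adm} yields
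\begin{equation}\label{eq:var}
\E\Big|\int_{t'}^{t'+t}Z(\psi)\Big|^2\lesssim t\int|\widehat{\varphi'}(p)|^2\sup_u|u(\psi)|^2\,dp .
\end{equation}
The supremum is over admissible $u$ with $z=(\ell^2t)^{-1}-i\alpha ck$, and $\psi$ may depend on $k$. For general $\varphi\in\mathcal S(\R)$, we add the rapidly decaying Poisson aliases. Since Lemma \ref{lem:ker} does not involve $k$ or $\Im z$, the bounds drawn from it remain valid, with $\|\varphi'\|_{L^2}^2+o(1)$ as the constant.

\subsection{Tightness}
By Mitoma's criterion \cite{Mi}, it suffices to treat each term of \eqref{eq:dyn} for a fixed $\varphi$. Integrals of processes bounded in $L^2$ are tight by Kolmogorov's criterion. If $\psi$ has degree at least two, then \eqref{eq:var} and Lemma \ref{lem:ker}(iii) give
\[
\E\Big|\int_{t'}^{t'+t}Z(\alpha\delta\psi)\Big|^2\lesssim\alpha^2\delta^2\ell\,t^{3/2},
\]
so these terms are tight too.

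It remains to treat $\int Z(\alpha r_0)$. With $R=1$, we have $2\chi\alpha r_0=L\mathsf C-S\mathsf C-\alpha(q_2+q_3)$. Let $M^{\mathsf C}$ and $\check M^{\mathsf C}$ be the forward and backward Dynkin martingales of $\ell^{-2}Z(\mathsf C)$. Then
\[
-2\int_0^tZ(S\mathsf C)=M^{\mathsf C}_t+\check M^{\mathsf C}_T-\check M^{\mathsf C}_{T-t}.
\]
Moreover, $\int_0^tZ(L\mathsf C)+M_t^{\mathsf C}$ is the increment of $\ell^{-2}Z(\mathsf C)$ plus the integral of a process bounded in $L^2$. On a time interval of length $\ell^{-2}$, the supremum of $|\ell^{-2}Z(\mathsf C)|$ has fourth moment $O(\ell^{-4})$, by Dynkin's formula and Burkholder's inequality. So it tends to zero uniformly on $[0,T]$.

Finally, the brackets of $M$, $M^{\mathsf C}$ and $\check M^{\mathsf C}$ converge to linear functions by the law of large numbers. The fourth powers of their jumps have expected sum $O(\ell^{-3})$. Hence all terms are tight, with continuous limits.

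\subsection{Identification of Limit Points}
The marginals of a limit point are white noises by the central limit theorem. Let first $\hat\varphi$ be compactly supported in $\R\setminus\{0\}$. Add to \eqref{eq:dyn} Dynkin's formula for $\ell^{-2}Z_t(\mathfrak F)$, whose $L^2$-norm is $O((\alpha\ell)^{-1})$. We get
\begin{equation}\label{eq:dyn2}
\mathcal Y^n_t(\varphi)-\mathcal Y^n_0(\varphi)-\int_0^t\Big(D\mathcal Y^n(\varphi'')+\alpha G\,Z(s_0s_1)\Big)=\hat M_t+\int_0^tZ(\mathcal R)+o(1)
\end{equation}
in $L^2$, where $\hat M$ is a martingale and, at wave number $k$,
\[
\mathcal R=\alpha\tilde J+(L+i\alpha ck)\mathfrak F-(D-\tfrac12)(s_0-s_1)-\alpha Gs_0s_1 .
\]
Proposition \ref{prop:fd} with $d=0$ gives $u(\mathcal R)=\alpha u(q-Gs_0s_1)+\mathrm{err}$. The first term tends to zero by \eqref{eq:riem}, Lemma \ref{lem:lim} and \eqref{eq:mass}, since only $U_{s,s}$ survives. This holds along every sequence of admissible functionals in (S), hence uniformly for $p$ in the support of $\hat\varphi$. By \eqref{eq:var}, the integral of $Z(\mathcal R)$ vanishes as $n\to\infty$ and then $R\to\infty$.

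The bracket $\langle\hat M\rangle_t$ converges in $L^2$ to $2D_Rt\|\varphi'\|_{L^2}^2$, where
\[
2D_R=\lim_n\frac12\Big\|s_0-s_1-\frac1{\sigma\chi}\nabla_{0,1}\sum_x\tau_x\mathsf C\Big\|^2 .
\]
As in Step 2 above, $\nabla_{0,1}\sum_x\tau_x\mathsf C=2(\xi_0g_1-\xi_1g_0)+O(R^{-1/2})$ in $L^2$. Since $g\perp\xi$, we obtain $2D_R\to1+4\|g\|^2/(\sigma^2\chi)=2D$. The fourth moments of $\hat M_t$ are bounded.

Let $Q_N$ be the average of $s_xs_{x'}$ over $0\le x\ne x'<N$. By Lemma \ref{lem:ker}(ii), $|u_{s,s}(0,j)-u_{s,s}(0,1)|\lesssim N^{1/2}$ for $|j|\le N$, and $|e^{ik}-1|\,\|u_{s,s}\|_2\lesssim1$. Thus $|u(s_0s_1-Q_N)|\lesssim N^{1/2}$ for every $k$. With $N=\lfloor\varepsilon\ell\rfloor$, \eqref{eq:var} gives
\[
\limsup_n\E\Big|\int_{t'}^{t'+t}\ell^{-1/2}Z(s_0s_1-Q_N)\Big|^2\lesssim\varepsilon t\|\varphi'\|_{L^2}^2 .
\]
The integral of $\ell^{-1/2}Z(Q_N)$ converges to $\mathcal A^\varepsilon$, because the omitted diagonal is $O(\ell^{1/2}/N)$ in $L^2$. This proves the energy estimate and identifies the nonlinear term in \eqref{eq:dyn2} as $\Lambda\mathcal A$.

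The martingale property follows for our $\varphi$. It extends to all $\varphi\in\mathcal S(\R)$ by density, since every term is continuous from $H^2(\R)$ to $L^2$. The time reversal is the spatial reflection of the same process, so it has the required property with $-\Lambda$. Uniqueness of energy solutions completes the proof.\qed

\section{Proof of Theorem \ref{thm:heat}: The Heat Mode}\label{sec:heat}

\subsection{The Burgers Hierarchy}
A symmetric function on $\R^m$ has \emph{momentum} $p$ if $U(y+t\mathbf 1)=e^{ipt}U(y)$. For functions of opposite momenta we integrate over $y_1=0$, and set
\[
(U,F)=\frac1{m!}\int UF,\qquad B(U,F)=\frac1{(m-1)!}\int U(y_1,y_1,y_2,\dots,y_m)\,\partial_1F(y).
\]
In $B$, the function $U$ has $m+1$ variables. In this subsection $\|U\|^2=(U,\overline U)$. Define
\[
\mathcal Q_m(U;F)=w(U_m,F)+D(\nabla U_m,\nabla F)-\Lambda B(U_{m+1},F)+\Lambda B(F,U_{m-1}).
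\]

\begin{lemma}\label{lem:hier}
Let $p\in\R$, $\Re w\ge0$ and $w\ne0$. There is a unique sequence $U_m\in H^1_{\rm loc}$ of momentum $p$, with $U_1=0$ and $\sum_m\|\nabla U_m\|^2<\infty$, such that
\begin{equation}\label{eq:hier}
\mathcal Q_m(U;F)=1_{m=2}F(0,0),\qquad m\ge2,
\end{equation}
for all smooth $F$ of momentum $-p$ with compact support modulo translations. The function $\Sigma_p(w)=U_2(0,0)$ is continuous in $(p,w)$, is analytic in $\Re w>0$, and has non-negative real part.
\end{lemma}
\begin{proof}
We need two bounds:
\begin{align}
|B(U,F)|&\le(m+1)^{3/4}\|U\|^{1/2}\|\nabla U\|^{1/2}\|\nabla F\|,\label{eq:B1}\\
|B(U,F)|&\lesssim m\,\|\nabla U\|\,(\|F\|+\|\nabla F\|).\label{eq:B2}
\end{align}
For the first, the Schwarz inequality and symmetry give
\[
|B(U,F)|^2\le\frac{\|\nabla F\|^2}{(m+1)!}\int\sum_{i\ne j}\delta_0(y_i-y_j)|U|^2 .
\]
The sum of Dirac masses is half the divergence of the vector field $(\sum_j\sgn(y_i-y_j))_i$, whose length is at most $(m+1)^{3/2}$. An integration by parts gives \eqref{eq:B1}.

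For the second, write the first two arguments of $U$ as $x\pm t$. Take a smooth cutoff $\omega(t)$ with $\omega(0)=1$ and $\omega(1)=0$. Then
\[
\int U|_{t=0}\,\partial_xF=-\int_{0<t<1}\big(\omega\,\partial_tU\,\partial_xF-\omega'\,\partial_xU\,F\big),
\]
and \eqref{eq:B2} follows.

Put $\mathsf d_m=\|\nabla U_m\|$ and $\bar{\mathsf d}_m=\mathsf d_{m-1}+\mathsf d_m+\mathsf d_{m+1}$. Equation \eqref{eq:hier} and the two bounds give $|w(U_m,F)|\lesssim m(1+\bar{\mathsf d}_m)(\|F\|+\|\nabla F\|)$. Taking for $F$ the function $\overline U_m$ times the square of a cutoff, we obtain
\begin{equation}\label{eq:L2}
\|U_m\|\lesssim m(1+\bar{\mathsf d}_m),
\end{equation}
locally uniformly in $w\ne0$.

\emph{Uniqueness.} Let $U$ solve the homogeneous problem, and put $\mathsf b_m=B(U_{m+1},\overline U_m)$. Testing with $\overline U_m$ gives
\[
w\|U_m\|^2+D\mathsf d_m^2=\Lambda(\mathsf b_m-\overline{\mathsf b}_{m-1}).
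\]
The left side has modulus at least $|w|\|U_m\|^2$. Let $\mathsf y_m=\|U_m\|^2/m$. By \eqref{eq:B1}, $|\mathsf b_m|\le(m+1)\mathsf y_{m+1}^{1/4}\mathsf d_{m+1}^{1/2}\mathsf d_m$. Hence $\mathsf y_m\lesssim(\mathsf y_m^{1/4}+\mathsf y_{m+1}^{1/4})\bar{\mathsf d}_m^{3/2}$, and Young's inequality gives
\[
\mathsf y_m\le\tfrac13\mathsf y_{m+1}+C\bar{\mathsf d}_m^2 .
\]
By \eqref{eq:L2} we may iterate this indefinitely, and find $\sum\mathsf y_m<\infty$. Then $\sum|\mathsf b_m|/m<\infty$, so $\liminf|\mathsf b_m|=0$. Summing real parts, $D\sum_{m\le M}\mathsf d_m^2\le|\Lambda\mathsf b_M|$. Therefore all $\mathsf d_m$ vanish, and so does $U$.

\emph{Existence.} For $\Re w>0$, the system truncated at $m\le M$ is solvable by the Lax--Milgram lemma, and
\[
D\sum\mathsf d_m^2\le\Re U_2(0,0)\lesssim\|U_2\|+\mathsf d_2 .
\]
With \eqref{eq:L2}, this bounds $\sum\mathsf d_m^2$ uniformly in $M$, and locally uniformly in $(p,w)$ up to the imaginary axis. Weak limits give solutions for all the stated parameters. Continuity follows from compactness and uniqueness, and analyticity from Montel's theorem.
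\end{proof}

If $\Lambda=p=0$, then $f(y)=U_2(0,y)$ solves $wf-2Df''=2\delta_0$. So $\Sigma_0(w)=(2Dw)^{-1/2}$ in this case.

\subsection{Convergence to the Hierarchy}
We now take
\[
u=\ell^{-1}\langle\mathsf R\,\cdot,s_0\rangle_k\ \text{ in (S)},\qquad u=\theta^{-1/2}\langle\mathsf R\,\cdot,e_0\rangle_k\ \text{ in (H)}.
\]
In (H), let $\hat u_n=\theta^{-1}\langle\mathsf Re_0,e_0\rangle_k$. It is bounded, and we pass to a subsequence with $\hat u_n\to\hat u$. Note that $\theta/\ell^3\to\mathfrak a$ and $\theta/n^2\to\mathfrak b$. Write $U^n_m$ and $\mathsf k^n_m$ for $U^n_{\mathbf f}$ and $\mathsf k^n_{\mathbf f}$ when $\mathbf f$ consists of $m$ legs $s$.

\begin{proposition}\label{prop:conv}
Assume $\alpha\delta\ell^{1/2}=O(1)$ and $\alpha G\ell^{1/2}\to\Lambda$. Along a subsequence, each $U^n_m$ converges weakly in $H^1_{\rm loc}$ to some $U_m$ of momentum $\bar p$, and $\sum\|\nabla U_m\|^2<\infty$. In \textup{(S)}, $\mathcal Q_m(U;F)=1_{m=1}F(0)$ for $m\ge1$, with $U_0=0$. In \textup{(H)}, $U_1=0$ and
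\begin{equation}\label{eq:src}
\mathcal Q_m(U;F)=-\frac{ip\sqrt{\mathfrak a}\,\hat u}{\sigma^2\varsigma}\,1_{m=2}F(0,0),\qquad m\ge2 .
\end{equation}
\end{proposition}
\begin{proof}
The components of $\mathsf h$ on products of $m$ legs $s$ are orthogonal for the Dirichlet form. So the energy bound follows by lower semicontinuity.

\emph{Test functions.} Fix a real $\phi\in C_c^\infty(\R)$, and put $F=\phi^{\otimes m}$, $\varphi_x=\ell^{-1/2}\phi(x/\ell)$ and $Y=\sum\varphi_xs_x$. As formal power series in $\zeta$,
\[
\mathcal E:=\frac{e^{\zeta Y}}{Ee^{\zeta Y}}=\sum_m\frac{\zeta^m}{m!}H_m=\prod_x(1+\mathsf P_x),\qquad\mathsf P_x=\sum_{b\ge1}(\zeta\varphi_x)^b\,\mathsf p_b(\eta_x).
\]
Here the $\mathsf p_b$ are centered polynomials in $s$, with $\mathsf p_1=s$. Each $H_m$ is a polynomial in $Y$, and $H_m'=mH_{m-1}$. Let $\Phi=\ell^{-1/2}H_m$. Expanding the product,
\begin{equation}\label{eq:Phi}
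\Phi=[F;s,\dots,s]+\ell^{-1/2}(\text{a finite sum of brackets with one-site entries}).
\end{equation}
Let $\phi'_\ell$ be the forward difference quotient of $\phi$, and let $[\,\cdot\,]$ refer to the kernel $\phi'_\ell\otimes\phi^{\otimes(m-1)}$. We compute $\ell v((z-L)\hat\Phi)$ in two ways, where $\hat\Phi=\Phi+m\ell^{-1}[\mathfrak F]$.

\emph{The source.} In (S) it equals $\langle\hat\Phi,s_0\rangle_k\to1_{m=1}\hat\phi(p)$. In (H), the definition of $v$ and the formula for $Le_0$ show that it equals
\[
O(\ell\theta^{-1/2})-\ell\theta^{1/2}\alpha(e^{ik}-1)\,\hat u_n\,\langle\hat\Phi,J^e\rangle_k .
\]
By \eqref{eq:Phi}, $\ell^{1/2}\langle\hat\Phi,J^e\rangle_k\to2\cdot1_{m=2}\,(\sigma^2\varsigma)^{-1}\int\phi^2$.

\emph{Noise and transport.} The correction in \eqref{eq:Phi} has $\|\cdot\|_1\lesssim\ell^{-3/2}$. For the main term, exchanges act as the lattice gradient, except near the diagonals. By the Schwarz inequality those edges contribute $O(\ell^{-1/2})$. So
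\[
-\ell v(S\Phi)=\tfrac12\int\nabla U^n_m\cdot\nabla F+o(1).
\]
Next,
\[
A\Phi=m\ell^{-3/2}H_{m-1}\,\ell^{-1/2}\sum_x\phi'_\ell(x/\ell)\,\tau_xJ .
\]
By Taylor's formula for $H_m$, the part $\frac c2(s_0+s_1)$ of $J$ contributes $\frac c2(\tau_{-1}-\tau_1)\Phi=-ic\sin k\,\Phi$, up to $\ell^{-3}$ times a sum of brackets. Together with $z\Phi$, it gives $(w+o(1))\int U^n_mF+o(1)$.

\emph{The nonlinear terms.} For a centered function $a$ and $\mathsf c=E[a_x\mathsf P_x]$, we have
\[
a_x\mathcal E=\mathsf c\,\mathcal E+\big((a_x-\mathsf c)(1+\mathsf P_x)\big)\diamond\mathcal E .
\]
For $a=r$ we have $\mathsf c=O(\varphi_x^2)$, and for $a=\xi$ we have $\mathsf c=\zeta\varphi_x/\sigma+O(\varphi_x^2)$. Using this at the two sites of $\tilde J$,
\[
(\tau_x\tilde J)\,\mathcal E=\big(\tau_x\tilde J+\zeta\varphi_x\tfrac12(a^*_x+a^*_{x+1})+\delta\mathcal T_x\big)\diamond\mathcal E,\qquad a^*=\frac2\sigma rs-\frac{2\rho}{\sigma^2}\xi .
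\]
Note that $\langle a^*,s\rangle=2G$. The remainder $\mathcal T_x$ consists of terms of degree two with coefficients $O(\ell^{-1/2})$, terms of degree one with coefficients $O(\ell^{-1})$, and constants. The constants are polynomials in $\varphi_x,\varphi_{x+1}$ of order at least two.

By Lemma \ref{lem:br}, the first two kinds contribute $O(\alpha\delta\ell^{1/4})=o(1)$. The constants are negligible because $\int\phi'\phi^b=0$, so the corresponding Riemann sums gain a factor $1/\ell$. The corrections \eqref{eq:Phi} to $H_{m-1}$ contribute $\alpha\delta\ell^{-1/2}o(\ell)$ next to the fast entry $\tilde J$. The corrections to $H_{m-2}$ contribute $O(\alpha\delta\ell^{1/4})$ next to $a^*$. So the contribution of $\tilde J$ to $\ell\alpha v(A\Phi)$ is
\[
m\,v([\alpha\tilde J])+m(m-1)\alpha\ell^{-1/2}\,v\big([\phi\phi'\otimes\phi^{\otimes(m-2)};a^*,s,\dots,s]\big)+o(1).
\]

Apply Proposition \ref{prop:fd} to the first term. It turns the coefficient $\frac12$ above into $D$, and leaves $m\alpha v([q])$. The kernels attached to $q$ and $a^*$ have integral $O(1/\ell)$, so the constants $\mathsf k^n$ drop out of these terms by \eqref{eq:const}. Expand the legs of $q$ and $a^*$ into $s$, $e$ and non-conserved parts. By Lemma \ref{lem:lim}, only the legs $s$ survive. For $m=2$ in (H), the term with $a^*$ vanishes by Lemma \ref{lem:br}. By \eqref{eq:riem} and \eqref{eq:mass}, the two terms converge to
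\[
m\Lambda\int U_{m+1}(y_1,y_1,y_2,\dots,y_m)\,\partial_1F\qquad\text{and}\qquad2m(m-1)\Lambda\int U_{m-1}\;\phi\phi'\otimes\phi^{\otimes(m-2)} .
\]

The constant $\mathsf k^n_m$ now appears only in $w\int U^n_mF$. Since $w\ne0$ and all other terms are bounded, the choice $\int\phi\ne0$ shows that $\mathsf k_m^n$ is bounded. So $U^n_m$ itself converges along a subsequence. Let $R\to\infty$, divide by $m!$, and integrate by parts in the last term. This is the claimed equation for the test function $\int e^{i\bar pt}F(\cdot+t\mathbf 1)dt$. Such functions span a dense set of test functions.
\end{proof}

\subsection{Even Potentials}
In case (b) of the theorem, $\alpha\delta\ell^{1/2}$ may diverge. The coupling of sound to heat must then be removed quantitatively.

\begin{proposition}\label{prop:even}
In \textup{(H)}, under hypothesis \textup{(b)}, $U^n_2$ converges along a subsequence to a solution of \eqref{eq:src} with $m=2$ and $\Lambda=0$.
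\end{proposition}
\begin{proof}
Let $F\in C_c^\infty(\R)$ be even and constant near $0$. Such functions are dense among the even functions of $H^1(\R)$. Put
\[
K^0(x,y)=e^{-ik(x+y)/2}F\Big(\frac{y-x}\ell\Big),\qquad\Phi=\ell^{-1/2}\sum_yK^0(0,y)\,s_0s_y .
\]
In $\mathcal H_k$, we have $A\Phi=2\ell^{-1/2}\sum_y(K^0(1,y)-K^0(0,y))Js_y$. After symmetrization, the part $\frac c2(s_0+s_1)$ of $J$ contributes
\[
-ic\sin(k/2)\,\ell^{-1/2}\sum_ye^{-iky/2}\big(F(\tfrac{y+1}\ell)+F(\tfrac{y-1}\ell)\big)s_0s_y .
\]
Let $H(y)=-e^{-iky/2}F'(y/\ell)$ and $[\psi]=\ell^{-1/2}\sum_yH(y)\,\psi s_y$. Then $\ell(K^0(1,y)-K^0(0,y))-H(y)=O(\ell^{-1}+k\ell)$. Since $\alpha k\ell=p/\ell$ and $\tilde J$ is fast, $\tilde J$ contributes $2v([\alpha\tilde J])+o(1)$ to $\ell\alpha v(A\Phi)$.

The kernel $H$ vanishes near the diagonal, so Proposition \ref{prop:fd} applies to $\hat\Phi=\Phi+2\ell^{-1}[\mathfrak F]$. The source, the noise and the constant $\mathsf k^n_2$ are treated as before. It remains to show that $\alpha u([q])\to0$.

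Here $\rho=0$, $s$ is odd and $e$ is even, and $q$ is odd under $\eta\mapsto-\eta$. So $q/\delta$ is a sum of monomials with an odd leg $a$ and an even leg $b$. Anchoring at $a$ changes $H$ by $O(1/\ell)$, which costs $O(\alpha\delta\ell^{-1/4})$. Let $M=\lceil1/\alpha\rceil=o(\ell)$, let $\varpi$ be the uniform probability on $\{6,\dots,M+5\}$, and write $\pm$ for $\sgn y$. By Lemma \ref{lem:ker}(ii), at a cost $O(\alpha\delta M^{1/2})$ we may replace each monomial of $[q/\delta]$ by
\[
T_{a,b}=\ell^{-1/2}\sum_{x,y}H(y)\,\varpi(\pm x)\,a_0b_xs_y .
\]
We claim that
\begin{equation}\label{eq:T}
\alpha|u(T_{a,b})|\lesssim M^{-1/2}+\alpha\sqrt{\log\ell}+\ell^{-1/4}.
\end{equation}
This suffices, since $\delta M^{-1/2}+\alpha\delta M^{1/2}\lesssim\alpha^{1/2}\delta\lesssim(\alpha\delta)^{1/2}\to0$ and $\log\ell\asymp\log n$.

The kernel of $T_{a,b}$ has $\|\cdot\|_2\lesssim M^{-1/2}$ and $\|\cdot\|_*\lesssim1$. So Lemma \ref{lem:nc} gives \eqref{eq:T} if $a$ or $b$ is non-conserved. By parity, only $T_{s,e}$ is left.

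Anchor $T_{s,e}$ at its other leg $s$, and use $e^{-iky}H(-y)=-H(y)$. This shows that $2T_{s,e}$ has kernel $K(x,y)-K(x-1,y)$, where
\[
K(x,y)=\ell^{-1/2}H(y)\sum_{j\le x}\big(\varpi(\pm j)-\varpi(\pm(y-j))\big).
\]
The kernel $K$ vanishes unless $x$ lies between $0$ and $y$, at distance at least $6$ from both. Also $\|K\|_2\lesssim\ell^{1/2}$. Its gradient, and $kK$, are sums of kernels with $\|\cdot\|_2\lesssim M^{-1/2}$ and $\|\cdot\|_*\lesssim1$.

Let $\Psi=\sum K(x,y)s_0e_xs_y$. Then $\|\Psi\|_1\lesssim M^{-1/2}$, so $\alpha|u(A\Psi)|\lesssim M^{-1/2}$ by \eqref{eq:adm}. The operator $A$ acts on the three legs separately. The currents $\tilde J$ and $J^e$ come with gradients of $K$. By Lemmas \ref{lem:nc} and \ref{lem:ker}(iii), their contribution is bounded by the right side of \eqref{eq:T}. The transport of the two legs $s$ has kernel
\[
\tfrac c2\big(e^{-ik}K(x-1,y-1)-e^{ik}K(x+1,y+1)+K(x,y+1)-K(x,y-1)\big).
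\]
This equals $-c(K(x,y)-K(x-1,y))$, up to second differences of $K$ and translates of $O(k)K$. The former contribute $O(\alpha M^{-1/2})$ by Lemma \ref{lem:ker}(ii). The latter contribute $O(\alpha k\ell^{1/2}\ell^{5/4})=O(\ell^{-1/4})$. This proves \eqref{eq:T}.
\end{proof}

\subsection{End of the Proof}
The equation $u((z-L)e_0)=\theta^{-1/2}$ reads
\begin{equation}\label{eq:e}
\big(w_0+\theta(1-\cos k)\big)\hat u_n+\alpha(1-e^{-ik})\,\theta^{1/2}u(J^e)=1 .
\end{equation}
If $n\alpha$ is bounded along a subsequence, then $\mathfrak a=0$, and the last term is $O(\alpha n^{1/2})=o(1)$ by Lemma \ref{lem:ker}(iii).

Otherwise we are in (H). By Lemma \ref{lem:lim}, $\ell^{-1/2}u(J^e)\to U_2(0,0)/(\sigma^2\varsigma)$. Propositions \ref{prop:conv} and \ref{prop:even}, together with Lemma \ref{lem:hier}, give
\[
U_2(0,0)=-\frac{ip\sqrt{\mathfrak a}\,\hat u}{\sigma^2\varsigma}\,\Sigma_0(icp).
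\]
Inserting this into \eqref{eq:e}, we find $\hat u_n\to(w_0+\Gamma(p))^{-1}$ for almost every $p$, with $\Sigma_0$ in place of $\Sigma$.

Now $\hat u_n$ is the Laplace transform of $t\mapsto\langle P^k_{\theta t}e_0,e_0\rangle_k$, which is the characteristic function of a probability measure. The limit is the Laplace transform of the characteristic function $e^{-t\Gamma(p)}$. Convergence of Stieltjes transforms gives weak convergence of the measures, so $\langle P^k_{\theta t}e_0,e_0\rangle_k\to e^{-t\Gamma(p)}$ for each $t$. Dominated convergence in $p$ yields the limit in the theorem.

It remains to show that $\Sigma_0=\Sigma$ when $\Lambda\ne0$. In this case the same sequence, at scale $\ell=(n/\alpha)^{1/2}$, satisfies the hypotheses of Theorem \ref{thm:sound}. Apply Proposition \ref{prop:conv} in (S), and write $U_1(y)=\hat Ue^{ipy}$. The equations with $m\ge2$ give $U_2(0,0)=-i\Lambda p\,\hat U\,\Sigma_p(w)$. The equation with $m=1$ then gives
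\[
\hat U=\lim_n\ell^{-2}\langle\mathsf Rs_0,s_0\rangle_k=\big(w+Dp^2+\Lambda^2p^2\Sigma_p(w)\big)^{-1}.
\]
By Theorem \ref{thm:sound} and the boundedness of fourth moments, this equals $\int_0^\infty e^{-wt}\int\cos(px)\,\mathsf S(t,dx)\,dt$. Subtract both expressions from $1/w$, divide by $p^2$, and let $p\to0$. We get
\[
\frac12\int_0^\infty e^{-wt}\mathsf m(t)\,dt=\frac{D+\Lambda^2\Sigma_0(w)}{w^2},
\]
which is \eqref{eq:Sigma}.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Note that $\Lambda\ne0$ forces $\mathfrak a>0$. Bal\'azs, Quastel and Sepp\"al\"ainen \cite[Section 1.3]{BQS} proved that $\mathsf m(t)\asymp t^{4/3}$ for large $t$. Hence $\Sigma(w)\asymp w^{-1/3}$ as $w\downarrow0$.

The Herglotz measure of $\Re\Sigma$ therefore has no atom at $0$, and
\[
\int_0^\infty\frac w{w^2+\omega^2}\,dN(\omega)\asymp w^{-1/3},\qquad N(\omega)=\int_0^\omega\Re\Sigma(iy)\,dy .
\]
This gives $N(w)\lesssim w^{2/3}$. Consequently the range $\omega>Mw$ contributes $O(M^{-4/3}w^{-1/3}+w)$ to the integral, and taking $M$ large gives $N(w)\gtrsim w^{2/3}$. The first claim follows.

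The functions $\Sigma^{\pm1/2}$ have argument in $[-\pi/4,\pi/4]$. Their moduli are thus at most $\sqrt2$ times their real parts, which are positive harmonic functions. Hence
\[
\frac1w\int_0^w|\Sigma(i\omega)|^{\pm1/2}d\omega\lesssim\Sigma(w)^{\pm1/2}\asymp w^{\mp1/6},
\]
and Chebyshev's inequality gives the second claim.
\end{proof}

\appendix
\section{Heuristics from Mode Coupling Theory}
The arguments in this appendix are not proofs, and they are not used above.

A non-conserved one-site function relaxes at rate $\alpha^2$. It enters the sound current with weight $\alpha$, so its Green--Kubo contribution is of order one. This is the term $D-\frac12$.

The heat mode at scale $n$ is driven by pairs of sound waves during the crossing time $n/\alpha$. The sound mode stops being Gaussian after a time $(\alpha G)^{-4}$. The ratio of these times is $\Lambda^4$, so that, by scaling, $p\to0$ in Corollary \ref{cor} corresponds to $\Lambda\to\infty$. We expect $\Sigma(i\omega)\sim C(i\omega)^{-1/3}$, which would identify a totally skewed $5/3$-stable process. This is a question about the SB equation alone. It seems to require control of $\mathsf m''(t)$, which we do not have.

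For even potentials, the leading self-coupling of the sound mode is cubic, and it is marginal in one dimension. This suggests that the logarithm in Theorem \ref{thm:heat}(b) cannot be removed in general.

\end{document}
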